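\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\hocolim}{\operatornamewithlimits{hocolim}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\stm}[2]{\bigskip\noindent (#1) {\bf #2.}\quad}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\bf \S #1}\nopagebreak\bigskip}

\begin{document}

\title{Iterated integrals of logarithmic forms and the $K(\pi,1)$ conjecture for mixed Tate motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
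\maketitle

\begin{abstract}
Suppose that multiple polylogarithms span the motivic Lie coalgebra of the fields $\QQ(x_1,\dots,x_N)$; this is a special case of Goncharov's {\it universality} conjecture. We prove that they then span it for every field of characteristic zero, and that the bar construction of the cycle algebra of every such field has no cohomology in positive degrees. So the $K(\pi,1)$ conjecture follows, in all weights, from Beilinson--Soul\'e vanishing and universality.
\end{abstract}

{\bf Contents}\smallskip

1. The motivic Lie coalgebra

2. Basic results on functors of fields

3. The $K(\pi,1)$ property

4. Iterated integrals of logarithmic forms

\bigskip

The subject of this paper is the category of mixed Tate motives over a field $F$, as defined by Bloch and Kriz [BK]. Its objects are the graded comodules over $H^0B(F)$, where $B(F)$ is the bar construction of Bloch's cycle algebra. Hanamura, Kimura and Terasoma [HKT] studied integrals of logarithmic forms in order to give this category a Hodge realization. Whether it has the extension groups it is meant to have,
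$$\Ext^i(\QQ(0),\QQ(n))=H^i(F,\QQ(n)),\eqno(*)$$
is another question. The answer is yes if $B(F)$ has cohomology only in degree zero, which is the {\it $K(\pi,1)$ conjecture} ([Be], [BK], [KM]). This conjecture has two halves. Vanishing in negative degrees amounts to the conjecture of Beilinson and Soul\'e. Vanishing in positive degrees is an additional assertion, and it is the one we study.

The basic examples of periods of mixed Tate motives are the multiple polylogarithms
$$I(a_0;a_1,\dots,a_n;a_{n+1})=\int_{a_0<z_1<\cdots<z_n<a_{n+1}}\frac{dz_1}{z_1-a_1}\wedge\cdots\wedge\frac{dz_n}{z_n-a_n}\,.$$
Goncharov's {\it universality conjecture} [Go1, Conjecture 17(a)] says that their motivic versions, with $a_i\in F$, generate $H^0B(F)$. On its face it concerns degree zero only. Our main result, Theorem (3.4), is that it controls all positive degrees:

\medskip
{\it If universality holds in weights $<n$ for the fields $\QQ(x_1,\dots,x_N)$, then for every field $F$ of characteristic zero it holds in weights $<n$, and $H^iB(F)$ vanishes for all $i>0$ in weights $\le n$.}
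\medskip

\noindent Beilinson--Soul\'e vanishing is not assumed here. We stress that this is an implication between open conjectures; we do not prove either of them. Theorems (2.2), (2.3) and (3.3) are unconditional.

For number fields the $K(\pi,1)$ conjecture follows from Borel's theorem (see [Le1], [DG]), and universality was recently proved by Kupers, Rudenko and Sierra [KRS2]. For general fields, formulas of type $(*)$ in terms of polylogarithms are known in weight two [Su1], in degree $i=n-1$ [Bo], and in part in weight three [KRS1]. In [KRS1] the description of the category and the formula $(*)$ are stated as Conjectures A.a and A.b. By Corollary (3.5), in characteristic zero the first implies the second, granted Beilinson--Soul\'e vanishing.

\bigskip
In \S1 we fix notation and list the facts on motivic cohomology that we use.

In \S2 we regard $B(F)$ as a functor of $F$. Theorem (2.2) says that it has no non-zero map to a functor which is unchanged by adjoining a variable. Theorem (2.3) says that it is determined by its values on rational function fields. Both are proved with generic matrices. They are in the spirit of Suslin's rational contractibility [Su2], and of the theorem of Bhatt and Lurie that $K$-theory is left Kan extended from smooth algebras [EHKSY, Appendix A]. Generic chains were used for polylogarithms by Hain and Yang [HY]. Our versions involve fields only, which is what \S3 needs.

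In \S3 we prove the main theorem. We pass from $F$ to $F(t)$ by inverting irreducible polynomials in order of degree, as Milnor, Bass and Tate did for Milnor $K$-theory ([Mi], [BT]), and Rudenko for polylogarithmic complexes [Ru]. Universality enters because a configuration of distinct points of a residue field lifts to polynomials of lower degree.

In \S4 we return to integrals. For fields containing $\overline\QQ$, and under Beilinson--Soul\'e vanishing, Theorem (4.4) replaces universality by a hypothesis in which no motives occur: the symbol of every homotopy invariant iterated integral of forms $df/f$, with $f$ rational, is a combination of symbols of multiple polylogarithms with rational arguments.

\sect{1. The motivic Lie coalgebra}

Complexes are complexes of $\QQ$-vector spaces, graded cohomologically. A complex is {\it connective} if it has no cohomology in positive degrees. Tensor products and colimits of complexes are derived, and functors take values in the derived $\infty$-category $D(\QQ)$.

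\stm{1.1}{Algebras} By an {\it algebra} we mean a commutative differential graded algebra $A=\bigoplus_{n\ge0}A_n$ with a second grading, the {\it weight}, such that $A_0\simeq\QQ$. Put $\bar A=\bigoplus_{n>0}A_n$. The bar construction $B(A)=\QQ\otimes_A\QQ$ has a natural filtration, finite in each weight, with graded pieces $(\bar A[1])^{\otimes r}$. Let $L(A)$ be the complex of derived indecomposables of $A$, shifted by $[1]$. We use the following standard facts (see [KM, Part IV] and [Lo, \S\S4.2, 4.5]).

(a) $L(A)$ is the Harrison complex, a natural direct summand of $B(A)$, and $H^*B(A)\cong\Sym H^*L(A)$.

(b) $A$ has a minimal model $(\Sym W,d)$, with $d$ decomposable and $W^{i+1}=H^iL(A)$.

(c) $L$ commutes with filtered colimits. A map $A\to A'$ gives a triangle
$$L(A)\to L(A')\to L(\QQ\otimes_AA').$$

\stm{1.2}{Lemma} {\it (1) If $H^i(A_m)=0$ for $i>1$ and $m\le n$, then $L(A)_m$ is connective for $m\le n$.

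(2) If $H^iL(A)_m=0$ for $i\ge0$ and $m\le n$, then $A_m$ is connective for $m\le n$.}

\begin{proof}
(1) In weights $\le n$ the complexes $(\bar A[1])^{\otimes r}$ are connective, hence so are $B(A)$ and its summand $L(A)$.

(2) The generators of weight $\le n$ of the minimal model have degree $\le0$.
\end{proof}

\stm{1.3}{The motivic algebra} Fix a base field $k$ of characteristic zero; the case $k=\QQ$ gives the statement in the introduction. All fields are extensions of $k$. A {\it rational field} is one of the form $k(x_1,\dots,x_N)$, $N\ge0$. A {\it ring} is a domain which is a filtered colimit of smooth $k$-algebras. For a ring $R$ let
$$N(R)=\bigoplus_{n\ge0}R\Gamma(\operatorname{Spec}R,\QQ(n)).$$
This is an algebra, functorial in $R$ and compatible with filtered colimits. For a field it is equivalent to Bloch's cycle algebra. It has the following properties ([MVW], [Le2], [CD], [Ri]).

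(M1) $N(R)\to N(R[t])$ is an equivalence.

(M2) If $f\in R$ defines a smooth connected divisor (or a limit of such), there is a triangle of $N(R)$-modules
$$N(R)\to N(R[1/f])\to N(R/f)(-1)[-1],$$
where $M(-1)_n=M_{n-1}$.

(M3) For a field $F$ one has $H^i(F,\QQ(n))=0$ for $i>n$, $N(F)_1=(F^\times\otimes\QQ)[-1]$ and $H^2(F,\QQ(2))=K^M_2(F)\otimes\QQ$.

(M4) There is an equivalence $K(F)\otimes\QQ\simeq\bigoplus_{n\ge0}N(F)_n[2n]$ of functors of $F$.

\medskip
We write $B(R)$ and $L(R)$ for $B(N(R))$ and $L(N(R))$, and $L_n(R)$ for the part of weight $n$. Put $\cL_n(R)=H^0L_n(R)$. For a field $F$ consider the condition
\begin{center}
$(\mathrm K_n)$\quad $L_n(F)$ is connective.
\end{center}
By (1.1)(a), $B(F)$ is connective in weights $\le n$ if and only if $(\mathrm K_m)$ holds for all $m\le n$. In those weights $\cL(F)$ is then the space of indecomposables of $H^0B(F)$, that is, the Lie coalgebra of Bloch and Kriz.

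\stm{1.4}{Definition} Let $X_r=\{(x_1,\dots,x_r)\mid x_i\ne x_j\text{ for }i\neq j\}\subset\mathbb A^r_k$. Let $P_n(F)\subset\cL_n(F)$ be the span of the elements $a^*\eta$, where $r\ge1$, $\eta\in\cL_n(X_r)$ and $a\in X_r(F)$. Its elements are called {\it polylogarithmic}. Consider the condition
\begin{center}
$(\mathrm U_n)$\quad $P_n(F)=\cL_n(F)$.
\end{center}

The motivic version of $I(a_0;a_1,\dots,a_n;a_{n+1})$ (see [Go2], [Le2]) is pulled back from $X_r$, where $r$ is the number of distinct $a_i$. So it lies in $P_n(F)$, and Goncharov's conjecture implies $(\mathrm U_n)$. Note that $P_n(F)$ contains the image of $\cL_n(k)$; for $k$ algebraic over $\QQ$ these constants are themselves sums of multiple polylogarithms [KRS2, Corollary B].

\stm{1.5}{Lemma} {\it Let $\Omega$ be a purely transcendental extension of $F$. Then $H^*L(F)\to H^*L(\Omega)$ is injective. An element of $\cL_n(F)$ which becomes polylogarithmic over $\Omega$ is polylogarithmic.}

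\begin{proof}
The field $\Omega$ is the filtered union of rings $R=F[t_1,\dots,t_s][1/f]$. So an equality $\xi=0$ or $\xi=\sum a_i^*\eta_i$ over $\Omega$ already holds over some $R$, with $a_i\in X_{r_i}(R)$. Since $F$ is infinite, there is an $F$-algebra map $R\to F$. Apply it to the equality.
\end{proof}

\sect{2. Basic results on functors of fields}

Let $\fF$ be the category of finitely generated extensions of $k$. We consider functors $\fF\to D(\QQ)$, extended to all fields by filtered colimits. They form the derived category of the abelian category of functors from $\fF$ to vector spaces, in which the objects $\QQ[\Hom_k(K,-)]$ are projective.

In this section $G$ denotes a finite product of general linear groups over $k$. Let $C^G$ be the functor sending $K$ to the bar complex of the abstract group $G(K)$ with rational coefficients, and let $\tilde C^G$ be the reduced complex. Let $\cT$ be the smallest class of functors which contains all the $\tilde C^G$ and is closed under shifts, colimits and retracts.

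\stm{2.1}{Proposition} {\it For $n\ge1$ the functor $L_n$ belongs to $\cT$.}

\begin{proof}
{\it Step 1.}\quad We show that $N(-)_n$ is in $\cT$. Let $E$ be the connected cover of the $K$-theory spectrum. By (M3) and (M4), $E\otimes\QQ=\bigoplus_{n\ge1}N(-)_n[2n]$, so it is enough to treat $E\otimes\QQ$. Let $C$ be the complex of reduced rational chains of $\Omega^\infty E=B\GL^+$. It is the colimit of the $\tilde C^{\GL_r}$, hence lies in $\cT$.

By the Milnor--Moore theorem the homology of $C$ is $\bigoplus_{j\ge1}\Sym^j(\pi_*E\otimes\QQ)$, and the natural map $C\to E\otimes\QQ$ induces the projection to $\Sym^1$. Multiplication by $2$ on $E$ induces an endomorphism $\psi$ of $C$, which acts on $\Sym^j$ by $2^j$ and is compatible with this map. Form the colimit of $C\to C\to\cdots$ along the maps $(\psi-2^2)\cdots(\psi-2^j)$, $j=2,3,\dots$. These maps are invertible on $\Sym^1$, and each other summand is killed by almost all of them. So the colimit is $E\otimes\QQ$, which therefore lies in $\cT$.

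{\it Step 2.}\quad By the K\"unneth formula $\tilde C^G\otimes\tilde C^{G'}$ is a retract of $\tilde C^{G\times G'}$. So $\cT$ is closed under tensor products. By (1.1), $L_n$ is a retract of a finite extension of shifts of tensor products $N(-)_{n_1}\otimes\cdots\otimes N(-)_{n_r}$, with $r\ge1$ and all $n_i\ge1$.
\end{proof}

\stm{2.2}{Theorem} {\it Let $\Phi$ be a functor from $\fF$ to vector spaces such that $\Phi(K)\to\Phi(K(t))$ is bijective for every $K$. Then $R\Hom(\cF,\Phi)=0$ for every $\cF$ in $\cT$.}

\begin{proof}
We may assume $\cF=\tilde C^G$. Its term of homological degree $q\ge1$ is
$$K\mapsto\QQ[G(K)^q]=\bigoplus_{x\in G^q}\QQ[\Hom_k(k(x),K)],$$
where $x$ runs over the points of the scheme $G^q$. This is projective. So $R\Hom(\tilde C^G,\Phi)$ is the complex of cochains $c:G(K)^q\to\Phi(K)$, $q\ge1$, which are natural in $K$.

Let $K(G)$ be the function field of $G$ over $K$, and $\gamma\in G(K(G))$ the generic point. As $K(G)$ is purely transcendental over $K$, we may identify $\Phi(K(G))$ with $\Phi(K)$. In particular the $K$-automorphisms of $K(G)$ act trivially on it. Given a cocycle $c$ of degree $q$, define a natural cochain by
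$$b(g_1,\dots,g_{q-1})=c(\gamma,g_1,\dots,g_{q-1})\in\Phi(K).$$
For $g_1\in G(K)$ there is a $K$-automorphism of $K(G)$ taking $\gamma$ to $\gamma g_1$. Hence $c(\gamma g_1,g_2,\dots,g_q)=b(g_2,\dots,g_q)$. The equation $(dc)(\gamma,g_1,\dots,g_q)=0$ now reads
\begin{align*}
c(g_1,\dots,g_q)=b(g_2,\dots,g_q)&+\sum_{i=1}^{q-1}(-1)^ib(g_1,\dots,g_ig_{i+1},\dots,g_q)\\
&+(-1)^qb(g_1,\dots,g_{q-1}).
\end{align*}
Thus $c=db$ for $q\ge2$, and $c=0$ for $q=1$.
\end{proof}

\stm{2.3}{Theorem} {\it Let $F\in\fF$ and $\Omega=F(t_1,t_2,\dots)$. Let $\cP$ be the set of rational subfields of $\Omega$, ordered by inclusion. For every $\cF$ in $\cT$ the map
$$\hocolim_{K\in\cP}\cF(K)\to\cF(\Omega)$$
is an equivalence.}

\begin{proof}
Both sides commute with colimits in $\cF$. The assertion holds for the constant functor $\QQ$, as $\cP$ has the least element $k$. So it is enough to prove it for $C=C^G$. We use homogeneous chains: $C_q(K)$ has a basis of simplices $(g_0,\dots,g_q)$ in $G(K)$, modulo left translation.

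{\it Step 1.}\quad Call a simplex {\it generic} if the entries of $g_0^{-1}g_1,\dots,g_0^{-1}g_q$ are algebraically independent over $k$. This does not depend on the order of the vertices and is inherited by faces. So the generic simplices span a subcomplex $C^\gen$, with
$$C^\gen_q(K)=\QQ[\Hom_k(k(G^q),K)].$$
The homotopy colimit of $C_q^\gen$ over $\cP$ is the sum, over the embeddings $e:k(G^q)\to\Omega$, of the chain complex of the poset of those $K\in\cP$ which contain the image of $e$. That image is rational, so this poset has a least element and is contractible. The assertion thus holds for each $C_q^\gen$, and hence for $C^\gen$. It remains to show that both sides vanish for $D=C/C^\gen$.

{\it Step 2.}\quad Let $\gamma_0,\dots,\gamma_d$ be independent generic points of $G$ over $K$, and put $K'=K(\gamma_0,\dots,\gamma_d)$. We claim that $D(K)\to D(K')$ is null-homotopic in degrees $\le d$, naturally in $K$.

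For $\sigma=(g_0,\dots,g_q)$ with $q\le d$, put $b_\sigma=g_0\gamma_q$. Write $b*(-)$ for the operation of inserting $b$ as first vertex. Define
$$s(\sigma)=b_\sigma*s(\partial\sigma),\qquad h(\sigma)=b_\sigma*(\sigma-h(\partial\sigma)),$$
starting from $s(\sigma)=(b_\sigma)$ and $h(\sigma)=b_\sigma*\sigma$ for $q=0$. These are the barycentric subdivision and its usual homotopy. They commute with left translation by $G(K)$, and by induction $\partial h+h\partial=\iota-s$, where $\iota:C(K)\to C(K')$ is the inclusion.

The vertices of a simplex of $s(\sigma)$ are of the form $g_i\gamma_e$, with distinct indices $e$. So $s$ takes values in $C^\gen(K')$. A simplex of $h(\sigma)$ consists of a face of $\sigma$ together with such vertices, so it is generic if $\sigma$ is. Hence $h$ descends to $D$ and satisfies $\partial h+h\partial=\iota$ there. This proves the claim.

{\it Step 3.}\quad A cycle $z$ of degree $d$ in $\hocolim_\cP D$ is supported on a finite subset $\cP_0$ of $\cP$. Choose $\gamma_0,\dots,\gamma_d\in G(\Omega)$ independent and generic over the compositum of the fields in $\cP_0$. Then $K\mapsto K'$ is an order-preserving map $\cP_0\to\cP$ with $K\subset K'$. So $z$ is homologous to its image under the maps $D(K)\to D(K')$, and this image is a boundary by Step 2. Similarly a cycle in $D(\Omega)$ is defined over a finitely generated field $K$, and bounds over a subfield $K'$ of $\Omega$.
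\end{proof}

\stm{2.4}{Corollary} {\it Let $n\ge1$.

(1) If $(\mathrm K_n)$ holds for all rational fields, it holds for all fields.

(2) If $(\mathrm K_n)$ and $(\mathrm U_n)$ hold for all rational fields, then $(\mathrm U_n)$ holds for all fields.}

\begin{proof}
By compatibility with filtered colimits we need only consider $F\in\fF$. By (2.1) and (2.3), $L_n(\Omega)$ is a colimit of the connective complexes $L_n(K)$, $K\in\cP$. So it is connective, and $\cL_n(\Omega)$ is spanned by the images of the $\cL_n(K)$. Both assertions therefore hold for $\Omega$, and by (1.5) for $F$.
\end{proof}

\sect{3. The $K(\pi,1)$ property}

The proof of Theorem (3.4) is an induction on the weight, in three steps.

(1) Inverting a prime element creates no cohomology of positive degree in weight $n$, provided the Lie coalgebra of the residue field can be lifted in lower weights. See (3.1).

(2) Polylogarithmic elements can be lifted if the primes of $F[t]$ are inverted in order of degree. So in weight $n$ and positive degrees, $F(t)$ has no more cohomology than $F$. See (3.2).

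(3) By Theorem (2.2), this forces the cohomology in positive degrees to vanish. See (3.3).

\stm{3.1}{Proposition} {\it Let $R$ be a localization of $F[t]$, $\pi$ a prime element of $R$, and $E=R/\pi$. Assume, for all $m<n$, that $L_m(R)$ and $L_m(E)$ are connective and that $\cL_m(R)\to\cL_m(E)$ is surjective. Then the cone of $L_m(R)\to L_m(R[1/\pi])$ is connective for all $m\le n$.}

\begin{proof}
Consider the algebras
$$A=\QQ\otimes_{N(R)}N(E),\qquad A'=\QQ\otimes_{N(R)}N(R[1/\pi]).$$
By (1.1)(c), $L(A)$ is the cone of $L(R)\to L(E)$. The assumptions give $H^iL(A)_m=0$ for $i\ge0$ and $m<n$. By (2) of (1.2), $A_m$ is connective for $m<n$.

Applying $\QQ\otimes_{N(R)}(-)$ to the triangle (M2), we get $A'_m\simeq A_{m-1}[-1]$ for $m\ge1$. So $H^i(A'_m)=0$ for $i>1$ and $m\le n$. By (1) of (1.2), $L(A')_m$ is connective for $m\le n$. By (1.1)(c) this is the cone in question.
\end{proof}

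\stm{3.2}{Proposition} {\it Assume that $(\mathrm K_m)$ and $(\mathrm U_m)$ hold for all $m<n$ and all finite extensions of $F$. Then the cone of $L_m(F)\to L_m(F(t))$ is connective for all $m\le n$.}

\begin{proof}
Well-order the monic irreducible polynomials of $F[t]$ so that those of smaller degree come first. For an initial segment $S$, let $R_S$ be obtained from $F[t]$ by inverting the elements of $S$. We show by transfinite induction that the cone of $L(F)\to L(R_S)$ is connective in weights $\le n$. For $S$ empty this is (M1), and limit steps follow by passing to filtered colimits.

Suppose it holds for $R=R_S$. Let $\pi$ be the next polynomial, and put $E=R/\pi=F[t]/\pi$. In weights $<n$ the complexes $L(F)$ and $L(E)$ are connective by assumption, and so is $L(R)$ by the induction hypothesis.

Let $a=(a_1,\dots,a_r)\in X_r(E)$. Represent $a_i$ by a polynomial $\tilde a_i$ of degree $<\deg\pi$. For $i\ne j$ the difference $\tilde a_i-\tilde a_j$ is non-zero of degree $<\deg\pi$, so it is a unit of $R$. Hence $\tilde a\in X_r(R)$, and for $\eta\in\cL_m(X_r)$ the element $\tilde a^*\eta\in\cL_m(R)$ lifts $a^*\eta$. By $(\mathrm U_m)$ for $E$, the map $\cL_m(R)\to\cL_m(E)$ is surjective for $m<n$.

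By (3.1) the cone of $L(R)\to L(R[1/\pi])$ is connective in weights $\le n$. So the same is true of the cone of $L(F)\to L(R[1/\pi])$.
\end{proof}

\stm{3.3}{Theorem} {\it For each $n\ge1$ the following are equivalent.

(i) $(\mathrm K_n)$ holds for all fields.

(ii) $(\mathrm K_n)$ holds for all rational fields.

(iii) $H^iL_n(F)\to H^iL_n(F(t))$ is surjective for all fields $F$ and all $i>0$.}

\begin{proof}
Clearly (i) implies (ii) and (iii), and (ii) implies (i) by (2.4). Assume (iii), and suppose that (i) is false. By (M3) and (1.1), $L_n(F)$ has no cohomology in degrees $\ge n$. So there is a largest $j$ for which the functor $\Phi=H^jL_n$ is non-zero, and $j>0$. Truncation gives a map of functors
$$\tau:L_n\to\Phi[-j]$$
which is the identity on $H^j$. By (iii) and (1.5), $\Phi(K)\to\Phi(K(t))$ is bijective for all $K$. By (2.1) and (2.2), $\tau$ is zero. Hence $\Phi=0$, a contradiction.
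\end{proof}

\stm{3.4}{Theorem} {\it Assume that $(\mathrm U_m)$ holds for all $m<n$ and all rational fields $k(x_1,\dots,x_N)$. Then every extension $F$ of $k$ satisfies $(\mathrm U_m)$ for $m<n$ and $(\mathrm K_m)$ for $m\le n$. In particular $H^iB(F)$ vanishes in weights $\le n$ for all $i>0$.}

\begin{proof}
For $n=1$ we have $L_1(F)=F^\times\otimes\QQ$, placed in degree zero. Let $n\ge2$. By induction, all fields satisfy $(\mathrm U_m)$ for $m<n-1$ and $(\mathrm K_m)$ for $m<n$. By (2) of (2.4) they also satisfy $(\mathrm U_{n-1})$. So (3.2) applies to every $F$ and gives condition (iii) of (3.3). Hence $(\mathrm K_n)$ holds.
\end{proof}

We say that $F$ satisfies (BS) if $H^i(F,\QQ(n))=0$ for $i\le0$ and $n>0$. Then $L(F)$ has no cohomology in negative degrees, so the minimal model of $N(F)$ is generated in degrees $\ge1$. Its generators of degree one form the Lie coalgebra $\cL(F)$, and the cobracket $\delta$ is the differential.

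\stm{3.5}{Corollary} {\it Assume $(\mathrm U_n)$ for all $n$ and all rational fields, and let $F$ be a field satisfying {\rm (BS)}. Then the $K(\pi,1)$ conjecture holds for $F$. The Lie coalgebra $\cL(F)$ consists of polylogarithmic elements, and the weight $n$ part of the complex
$$\cL(F)\to\Lambda^2\cL(F)\to\Lambda^3\cL(F)\to\cdots,$$
starting in degree one, computes $H^*(F,\QQ(n))$ for $n\ge1$. In particular $(*)$ holds.}

\begin{proof}
By (3.4) and (BS), $L(F)$ is concentrated in degree zero, and hence so is $B(F)$. The minimal model of $N(F)$ is then $(\Lambda\cL(F),\delta)$. This complex also computes the extension groups of graded $\cL(F)$-comodules.
\end{proof}

\stm{3.6}{Example} The condition $(\mathrm U_1)$ is clear. In weight two there is an exact sequence
$$0\to H^1(F,\QQ(2))\to\cL_2(F)\to\Lambda^2F^\times\otimes\QQ\to K_2^M(F)\otimes\QQ.$$
The kernel on the right is spanned by the elements $a\wedge(1-a)$, which lift to $P_2(F)$ because the Steinberg relation holds on $X_3$. For a rational field the group on the left equals $H^1(k,\QQ(2))$, by (M1)--(M3). So $(\mathrm U_2)$ holds for rational fields. Theorem (3.4) gives $(\mathrm K_3)$ and $(\mathrm U_2)$ for all fields. For $k=\QQ$, the latter recovers the fact that $K_3^{\rm ind}(F)\otimes\QQ$ is expressed by dilogarithms, a part of Suslin's theorem [Su1].

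\sect{4. Iterated integrals of logarithmic forms}

In this section $k$ is algebraically closed, and we assume (BS) for all extensions of $k$. For a rational field $K$ put $V=(K^\times/k^\times)\otimes\QQ$. The irreducible polynomials, taken up to scalars, form a basis of $V$.

\stm{4.1}{Definition} An element $\sum c\,f_1\otimes\cdots\otimes f_n$ of $V^{\otimes n}$ is an {\it integrable word} if for $1\le i<n$
$$\sum c\,f_1\otimes\cdots\otimes(\dlog f_i\wedge\dlog f_{i+1})\otimes\cdots\otimes f_n=0$$
in $V^{\otimes(i-1)}\otimes_\QQ\Omega^2_{K/k}\otimes_\QQ V^{\otimes(n-i-1)}$. For $k\subset\mathbb C$ this is Chen's condition for the iterated integral $\sum c\int\dlog f_1\cdots\dlog f_n$ to be homotopy invariant [Ch].

An {\it integrable word on $X_r$} is one whose letters are differences $x_i-x_j$. These are the symbols of multiple polylogarithms (compare [Br]). Consider the condition

\medskip
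$(\mathrm S_n)$\quad For every rational field $K$, every integrable word in $V^{\otimes n}$ is a $\QQ$-linear combination of words $a^*w$, where $w$ is an integrable word on some $X_r$ and $a\in X_r(K)$.
\medskip

Put $\cH=H^0B$, a Hopf algebra with indecomposables $\cL$. The iterated coproduct defines the {\it symbol}
$$\cS:\cH_n(K)\to\cH_1(K)^{\otimes n}\to V^{\otimes n}.$$
It is a map of Hopf algebras to the shuffle algebra on $V$. So it induces a map, also written $\cS$, from $\cL(K)$ to the cofree Lie coalgebra on $V$. The cobracket of the latter is injective in weights $\ge2$.

Every symbol is an integrable word. Indeed, the cocycle condition in the bar complex says that multiplying two adjacent letters gives zero in $H^2(K,\QQ(2))$, and we may apply $\dlog$.

\stm{4.2}{Lemma} {\it Every integrable word on $X_r$ is the symbol of an element of $\cH(X_r)$.}

\begin{proof}
The map $X_j\to X_{j-1}$ is the complement of $j-1$ disjoint sections in an affine line. By (M1) and (M2), $N(X_j)$ is free over $N(X_{j-1})$ on $1$ and the classes of the units $x_j-x_i$, $i<j$. These classes satisfy Arnold's relations, by the Steinberg relation. So the cohomology of $A=\QQ\otimes_{N(k)}N(X_r)$ is Arnold's algebra, the algebra of forms generated by the $\dlog(x_i-x_j)$ [Ar].

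Its part of weight $m$ lies in degree $m$. Hence $A$ is equivalent to its cohomology, and $H^0B(A)$ is the space of integrable words on $X_r$. A point of $X_r(k)$ splits the triangle $L(k)\to L(X_r)\to L(A)$. So $\cH(X_r)\to H^0B(A)$ is surjective on indecomposables, and hence surjective. This map is the symbol.
\end{proof}

\stm{4.3}{Proposition} {\it For a rational field $K$, the kernel of $\cS$ on $\cL_n(K)$ is $\cL_n(k)$.}

\begin{proof}
By (1.5) we may regard $\cL'=\cL(k)$ as a subspace of $\cL=\cL(K)$; it is killed by $\cS$. Put $\cL''=\cL/\cL'$. The case $n=1$ is clear. Let $n\ge2$, and assume that $\cS$ is injective on $\cL''$ in weights $<n$. Let $\xi\in\cL_n$ satisfy $\cS\xi=0$.

{\it Step 1.}\quad The image of $\delta\xi$ in $\Lambda^2\cL''$ is zero, since it maps to $\delta\cS\xi$ under an injection. So
$$\delta\xi=y+\sum a_i\wedge\eta_i,$$
where $y\in\Lambda^2\cL'$, the $a_i\in\cL'$ are homogeneous and linearly independent, and the $\eta_i\in\cL$ are homogeneous. Reading $\delta\delta\xi=0$ in $\cL'\otimes\Lambda^2\cL''$, we see that $\delta\eta_i$ vanishes in $\Lambda^2\cL''$. If $\eta_i$ has weight $\ge2$, it follows that $\cS\eta_i=0$, so $\eta_i\in\cL'$ and the term can be absorbed in $y$. We may thus write
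$$\delta\xi=y+\sum_fa_f\wedge f,\qquad a_f\in\cL_{n-1}(k),$$
where $f$ runs over finitely many non-proportional irreducible polynomials. Now $\delta\delta\xi=0$ gives $\delta y=0$ and $\delta a_f=0$. In particular $a_f\in H^1(k,\QQ(n-1))$.

{\it Step 2.}\quad We have $[y]+\sum a_f\cdot\{f\}=0$ in $H^2(K,\QQ(n))$, and $[y]$ comes from $k$. Taking the residue along $f=0$ shows that $a_f$ vanishes over the function field of this divisor. Evaluating at a general $k$-point gives $a_f=0$. So $[y]$ vanishes over $K$, and by evaluation it vanishes over $k$. Thus $y=\delta\xi_0$ with $\xi_0\in\cL_n(k)$, and $\xi-\xi_0\in H^1(K,\QQ(n))$.

{\it Step 3.}\quad For any field $F$, the cokernel of $H^1(F,\QQ(n))\to H^1(F(t),\QQ(n))$ embeds in a sum of groups $H^0(E,\QQ(n-1))$, by (M1) and (M2). These vanish by (BS). Adjoining the variables one at a time, we find that $\xi-\xi_0$ comes from $k$.
\end{proof}

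\stm{4.4}{Theorem} {\it Let $k$ be algebraically closed of characteristic zero, and assume {\rm (BS)} for all extensions of $k$. If $(\mathrm S_m)$ holds for all $m<n$, then for every extension $F$ of $k$ the complex $B(F)$ has cohomology only in degree zero in weights $\le n$. If $(\mathrm S_m)$ holds for all $m$, then the $K(\pi,1)$ conjecture and $(\mathrm U_m)$, for all $m$, hold for every such $F$.}

\begin{proof}
Let $K$ be rational, $m<n$ and $\xi\in\cL_m(K)$. Lift $\xi$ to $\cH_m(K)$. The symbol of the lift is an integrable word. By $(\mathrm S_m)$ and (4.2), there is $\xi'\in P_m(K)$ with $\cS\xi'=\cS\xi$. By (4.3), $\xi-\xi'$ lies in $\cL_m(k)\subset P_m(K)$. So $(\mathrm U_m)$ holds for rational fields, and we conclude by (3.4) and (BS).
\end{proof}

\stm{4.5}{Remark} The condition $(\mathrm S_n)$ is reasonable only when $k$ is algebraically closed. Over $\QQ(x)$ the word $(x^2+1)\otimes(x-2)$ is integrable. It is not a symbol, because the tame symbol of $\{x^2+1,x-2\}$ at $x=\sqrt{-1}$ has no non-zero power in $\QQ^\times$. Theorem (3.4) needs no such restriction on $k$.

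\bigskip\bigskip
\noindent{\bf References}
\smallskip

[Ar] Arnold, V. I.: The cohomology ring of the colored braid group, Math. Notes 5 (1969), 138--140.

[BT] Bass, H. and Tate, J.: The Milnor ring of a global field, in Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973.

[Be] Beilinson, A.: Height pairing between algebraic cycles, in Lecture Notes in Math. 1289, Springer, 1987.

[BK] Bloch, S. and Kriz, I.: Mixed Tate motives, Ann. of Math. 140 (1994), 557--605.

[Bo] Bolbachan, V.: On Goncharov's conjecture in next to Milnor degree, preprint, 2024.

[Br] Brown, F.: Multiple zeta values and periods of moduli spaces $\overline{\mathfrak M}_{0,n}$, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 371--489.

[Ch] Chen, K.-T.: Iterated path integrals, Bull. Amer. Math. Soc. 83 (1977), 831--879.

[CD] Cisinski, D.-C. and D\'eglise, F.: Triangulated categories of mixed motives, Springer, 2019.

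[DG] Deligne, P. and Goncharov, A.: Groupes fondamentaux motiviques de Tate mixte, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005), 1--56.

[EHKSY] Elmanto, E., Hoyois, M., Khan, A., Sosnilo, V. and Yakerson, M.: Modules over algebraic cobordism, Forum Math. Pi 8 (2020), e14.

[Go1] Goncharov, A.: Polylogarithms in arithmetic and geometry, Proc. ICM Z\"urich 1994, Birkh\"auser, 1995, 374--387.

[Go2] Goncharov, A.: Galois symmetries of fundamental groupoids and noncommutative geometry, Duke Math. J. 128 (2005), 209--284.

[HY] Hain, R. and Yang, J.: Real Grassmann polylogarithms and Chern classes, Math. Ann. 304 (1996), 157--201.

[HKT] Hanamura, M., Kimura, K. and Terasoma, T.: Integrals of logarithmic forms on semi-algebraic sets and a generalized Cauchy formula, Parts I and II, preprints.

[KM] Kriz, I. and May, J. P.: Operads, algebras, modules and motives, Ast\'erisque 233 (1995).

[KRS1] Kupers, A., Rudenko, D. and Sierra, I.: The Goncharov Lie coalgebra of a field, arXiv:2606.23863.

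[KRS2] Kupers, A., Rudenko, D. and Sierra, I.: Mixed Tate motives over number fields, arXiv:2608.26392.

[Le1] Levine, M.: Tate motives and the vanishing conjectures for algebraic $K$-theory, in Algebraic $K$-theory and algebraic topology, Kluwer, 1993.

[Le2] Levine, M.: Tate motives and the fundamental group, in Cycles, motives and Shimura varieties, Tata Inst. Fund. Res., 2010.

[Lo] Loday, J.-L.: Cyclic homology, 2nd edition, Springer, 1998.

[MVW] Mazza, C., Voevodsky, V. and Weibel, C.: Lecture notes on motivic cohomology, Clay Math. Monographs 2, 2006.

[Mi] Milnor, J.: Algebraic $K$-theory and quadratic forms, Invent. Math. 9 (1970), 318--344.

[Ri] Riou, J.: Algebraic $K$-theory, $\mathbb A^1$-homotopy and Riemann--Roch theorems, J. Topology 3 (2010), 229--264.

[Ru] Rudenko, D.: The strong Suslin reciprocity law, Compositio Math. 157 (2021), 649--676.

[Su1] Suslin, A.: $K_3$ of a field, and the Bloch group, Trudy Mat. Inst. Steklov 183 (1990), 180--199.

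[Su2] Suslin, A.: On the Grayson spectral sequence, Trudy Mat. Inst. Steklova 241 (2003), 218--253.

\end{document}
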